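\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem*{example}{Example}
\newcommand{\bA}{\mathbf A}
\newcommand{\bH}{\mathbb H}
\newcommand{\cU}{\mathcal U}
\newcommand{\CSP}{\mathrm{CSP}}
\newcommand{\Sol}{\mathrm{Sol}}
\newcommand{\NP}{\textsf{NP}}
\newcommand{\Ext}{$H$-\textsc{ColoringExt}}
\newcommand{\abs}{\trianglelefteq}

\title{Extending homomorphisms in graphs with no long induced paths:\\ a dichotomy for every finite target}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The \Ext{} problem asks whether a partial map from a graph $G$ to a fixed graph $H$ extends to a homomorphism. It is a special case of the constraint satisfaction problem (CSP) over a fixed finite structure. We classify all these problems on instances with no long induced path.

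For every finite relational structure, either its CSP is solvable in time $n^{O(\log^2 n)}$ on $P_t$-free instances for every $t$, or it is \NP-complete on $P_t$-free instances for some $t$. The hard structures are those with a biclique on whose two sides every polymorphism acts as the same projection.

The main ingredient is a localized form of the Bulatov--Zhuk theorem. Every finite-domain CSP reduces in polynomial time to its connected subinstances in which all domains have a common two-element factor consisting of projections.
\end{abstract}

\section{Introduction}
A graph is \emph{$F$-free} if it has no induced subgraph isomorphic to $F$, and $P_t$ is the path on $t$ vertices. Connected $P_t$-free graphs have balanced separators dominated by few vertices, which helps branching algorithms. They may also contain large bicliques, which can hide hard instances. We determine which of these effects prevails for each homomorphism problem with a finite target.

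\paragraph{Colorings and list homomorphisms in $P_t$-free graphs.}
For every $t$, \textsc{3-Coloring} of $P_t$-free graphs is solvable in time $n^{O(\log^2 n)}$~\cite{PPR}, and a recent preprint gives a polynomial algorithm~\cite{Poly3}. In contrast, \textsc{4-Coloring} is \NP-hard in $P_7$-free graphs~\cite{Huang}. Okrasa and Rzążewski~\cite{OR} extended this distinction to \textsc{List $H$-Coloring}. For each $H$, that problem is either quasipolynomial in $P_t$-free graphs for all $t$, or hard for some $t$. Hardness comes from a suitably placed four-cycle, called a \emph{predator}.

\paragraph{Constraint satisfaction.}
Let $\bH$ be a finite structure with finitely many relations. An instance of $\CSP(\bH)$ consists of variables and constraints $R(x_1,\dots,x_k)$, where $R$ is a relation of $\bH$. Its \emph{Gaifman graph} joins two variables if they occur in a common constraint, and we call the instance $P_t$-free if this graph is. Bulatov~\cite{Bul} and Zhuk~\cite{Zhuk20} proved that $\CSP(\bH)$ is polynomial if $\bH$ has a Taylor polymorphism, and it is \NP-complete otherwise~\cite{BJK}. Further proofs and algorithms for the Taylor case appear in~\cite{Zhuk24,Univ,FPT}. CSPs on digraphs with a forbidden directed path are studied in~\cite{GM}.

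\paragraph{Our motivation.}
Dębski, Lonc, Okrasa, Piecyk, and Rzążewski~\cite{DLOPR} studied \Ext{} in $F$-free graphs when $H$ is a wheel. They stressed that much less is understood once arbitrary lists are unavailable. Hardness then no longer passes from an induced subgraph of $H$ to $H$, and even on unrestricted inputs the classification of \Ext{} rests on the CSP dichotomy.

For general targets this difficulty cannot be avoided. If $\bH$ has the full binary relation, then the Gaifman graph of any instance can be made complete. So an algorithm for $P_t$-free instances has to solve every tractable CSP. It also has to solve \textsc{3-Coloring} of $P_t$-free graphs, and instances in which the two kinds of constraints interact.

\paragraph{Our contribution.}
A \emph{polymorphism} of $\bH$ is a homomorphism $f\colon\bH^\ell\to\bH$. It is \emph{idempotent} if $f(a,\dots,a)=a$ for all $a$. A \emph{hard biclique} of $\bH$ consists of sets $A=A_0\sqcup A_1$ and $B=B_0\sqcup B_1$, with all four parts nonempty, such that
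\begin{enumerate}[(i)]
\item $A\times B$ is contained in the projection of a relation of $\bH$ onto two distinct positions, and
\item for each idempotent polymorphism $f$ there is an index $i$ such that, for all $\varepsilon\in\{0,1\}^\ell$,
\[f(A_{\varepsilon_1},\dots,A_{\varepsilon_\ell})\subseteq A_{\varepsilon_i}\quad\text{and}\quad f(B_{\varepsilon_1},\dots,B_{\varepsilon_\ell})\subseteq B_{\varepsilon_i}.\]
\end{enumerate}
Recall that the \emph{core} of $\bH$ is its smallest retract. It defines the same CSP. Below, $n$ is the number of variables.

\begin{theorem}\label{thm:main}
Let $\bH$ be a finite relational structure.
\begin{enumerate}
\item If the core of $\bH$ has no hard biclique, then for every $t$ the $P_t$-free instances of $\CSP(\bH)$ can be solved in time $n^{O(\log^2n)}$.
\item Otherwise, $\CSP(\bH)$ is \NP-complete on $P_t$-free instances for some $t$. Under the Exponential Time Hypothesis (ETH) it cannot be solved on them in time $2^{o(\sqrt n)}$, nor in time $2^{o(n)}$ if all relations have arity at most two.
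\end{enumerate}
\end{theorem}

A graph together with all singleton unary relations is a core, so we obtain the following.

\begin{corollary}\label{cor:ext}
Let $H$ be a loopless graph. If $H$ has no hard biclique, then \Ext{} is solvable in time $n^{O(\log^2n)}$ in $P_t$-free graphs for every $t$. Otherwise, for some $t$, it is \NP-complete in $P_t$-free graphs and has no $2^{o(n)}$-time algorithm under the ETH.
\end{corollary}

The algorithm rests on a theorem about arbitrary instances. A \emph{projection type} is a two-element algebra all of whose operations are projections. An algebra \emph{involves} a projection type $\xi$ if one of its subalgebras maps homomorphically onto $\xi$. Having no Taylor term is equivalent to involving some projection type. Suppose that each variable of an instance has a subalgebra as its domain. The \emph{$\xi$-components} are the components of the Gaifman graph induced on the variables whose domains involve $\xi$.

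\begin{theorem}[Localization]\label{thm:local}
Fix a finite idempotent algebra $\bA$ and an integer $k$. An instance over $\bA$ of arity at most $k$ can be solved in polynomial time, given an oracle for its restrictions to subsets of $\xi$-components, where $\xi$ ranges over the projection types.
\end{theorem}

Restrictions are defined in Section~\ref{sec:prelim}. If $\bA$ has a Taylor term, then the oracle is never called, and we recover the algorithmic half of the CSP dichotomy. More generally, an instance is solvable in polynomial time whenever all its $\xi$-components have treewidth $O(\log n)$. Components for different types may overlap, and the rest of the instance is arbitrary.

Let us outline the proof of Theorem~\ref{thm:main}. If there is no hard biclique, then every edge inside a $\xi$-component is a nontrivial constraint. Branching as in~\cite{PPR} therefore halves the component. Variables that cease to involve $\xi$ remain in the instance and keep the halves connected, but Theorem~\ref{thm:local} still lets us treat the halves separately. This gives a recursion of logarithmic depth.

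We prove Theorem~\ref{thm:local} without using the CSP dichotomy, although the proof borrows many ideas from that area. Shrinking domains to strong subalgebras and to classes of globally defined congruences is Zhuk's scheme~\cite{Zhuk20,Zhuk21,Zhuk24}. Centralizers and strands come from Bulatov~\cite{Bul}, and moving solutions by polynomial maps from Maróti~\cite{Mar}. Lemma~\ref{lem:lift} adapts an argument of Kozik~\cite{Kozik}. The new ingredients are a form of absorption relative to a projection type, and an analysis of dependencies between variables that needs no Taylor term (Lemmas~\ref{lem:dep}--\ref{lem:split}).

\section{Preliminaries}\label{sec:prelim}
Fix a finite idempotent algebra $\bA$. By an \emph{algebra} we mean a quotient of a subalgebra of a finite power of $\bA$. Equivalently, it is a finite member of the variety generated by $\bA$. Subalgebras are nonempty and are identified with their universes, and we write $X\le Y$. By idempotence, singletons and congruence classes are subalgebras. A \emph{polynomial} is a term with constants substituted for some variables.

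A relation $R\le\prod D_i$ is \emph{subdirect} if it projects onto every $D_i$. A subdirect $Q\le X\times P$ is \emph{linked} if it is connected as a bipartite graph. We view $\Gamma\le X^2$ as an undirected graph on $X$, and a set is \emph{connected in} $\Gamma$ if it lies in one component. If $\Gamma$ is reflexive, then its components are the classes of a congruence.

Let $\Xi$ be the set of projection types among our algebras, up to isomorphism. For a term $f$, let $\xi(f)$ be the position onto which $f$ projects in $\xi$. An algebra \emph{avoids} $\xi$ if it does not involve it. We put $\Xi_0=\Xi\cup\{0\}$ and agree that every algebra avoids the dummy symbol $0$.

\begin{lemma}\label{lem:types}
Let $\xi\in\Xi$. The algebras avoiding $\xi$ are closed under subalgebras, quotients, and finite products. In particular, $\bA$ involves $\xi$, so $\Xi$ is finite. There are binary terms $f,g$ that agree on all algebras avoiding $\xi$ and satisfy $\xi(f)\ne\xi(g)$.
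\end{lemma}
\begin{proof}
Only products need an argument. Let $S\le X\times Y$ map onto $\xi$. If the map is nonconstant on some $S\cap(\{x\}\times Y)$, then $Y$ involves $\xi$. Otherwise it factors through the first coordinate, and $X$ involves $\xi$.

Consequently, the finite algebra of binary terms has a largest quotient avoiding $\xi$. The map $f\mapsto\xi(f)$ cannot factor through this quotient, which gives $f$ and $g$.
\end{proof}

An \emph{instance over $\bA$} has a domain $D_y\le\bA$ for each variable $y$. Each constraint has a scope of distinct variables, and its relation is a subalgebra of the corresponding power of $\bA$. A \emph{restriction} to a set $Y$ of variables is obtained by deleting the other variables, projecting the constraints accordingly, and possibly shrinking domains and relations to subalgebras. Its Gaifman graph is the subgraph induced by $Y$. A restriction of a restriction is again a restriction.

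\section{Reduction from $P_t$-free instances to localization}\label{sec:branch}
In this section we derive the first part of Theorem~\ref{thm:main} from Theorem~\ref{thm:local}. We assume that $\bH$ is a core with no hard biclique, and let $\bA$ be its algebra of idempotent polymorphisms. A $P_t$-free instance $\Theta$ of $\CSP(\bH)$ is naturally an instance over $\bA$.

For adjacent variables $x,z$, fix a constraint of $\Theta$ containing both. Let $E_{xz}$ be the projection of its relation onto two positions occupied by $x$ and $z$. Every solution of a restriction containing $x$ and $z$ satisfies $E_{xz}$. The absence of hard bicliques means that
\begin{equation}\label{eq:edge}
\text{if $A,B\le\bA$ involve the same $\xi\in\Xi$, then $A\times B\not\subseteq E_{xz}$.}
\end{equation}

We use the Gyárfás path argument in the following form~\cite{Bacso}. Every connected $P_t$-free graph $C$ has a set $X$ of at most $t$ vertices such that each component of $C-N[X]$ has at most $|C|/2$ vertices.

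\begin{lemma}\label{lem:branch}
Let $\Theta'$ be a restriction of $\Theta$ with $m\ge2$ variables, and let $\xi\in\Xi$. In time $m^{O(\log m)}$ we can list restrictions of $\Theta'$, on the same variables, such that each solution of $\Theta'$ solves one of them and all their $\xi$-components have at most $m/2$ vertices.
\end{lemma}
\begin{proof}
We branch on the domains. Let $G$ be the graph induced by the variables whose current domains involve $\xi$. The \emph{weight} of a path is the sum of the sizes of its domains. Let $w(u,v)$ be the total weight of the induced $u$--$v$ paths in $G$, and let $\Phi=\sum_{\{u,v\}}\log(1+w(u,v))$. Then $\Phi=O(m^2\log m)$, and no $w(u,v)$ increases when domains shrink.

Suppose that $G$ has a component $C$ with $|C|>m/2$, and take $X$ as above. For at least $|C|^2/4$ pairs of distinct vertices of $C$, every path between them meets $N[X]$, and hence contains a neighbor of a vertex of $X$. Classify a neighbor $z$ of $x\in X$ by the triple $(x,D_z,E_{xz})$. There are $O(1)$ triples. So there is a triple $(x,B,E)$ with the following property: for $\Omega(m^2)$ pairs $u,v$ in $C$, a constant fraction of $w(u,v)$ comes from paths containing a neighbor of this class. We find such a triple by listing all induced paths.

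The set $A'=\{a\in D_x:\{a\}\times B\subseteq E\}$ is empty or a subalgebra, and $A'\ne D_x$ by~\eqref{eq:edge}. In one branch we replace $D_x$ by $A'$. For each $a\in D_x\setminus A'$ we make a branch of the second kind. There we set $D_x=\{a\}$ and shrink the domain of each neighbor in the chosen class to $\{b\in B:(a,b)\in E\}\subsetneq B$. Branches with an empty domain are discarded.

In a branch of the second kind, each affected path disappears or loses at least one unit of its bounded weight. Thus $\Phi$ drops by $\Omega(m^2)$. Every root-to-leaf path has $O(m)$ steps, of which $O(\log m)$ are of the second kind, and the bound follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(1)]
For a restriction $\Theta'$, let $\mu(\Theta')=\sum_{\xi\in\Xi}\lceil\log_2 m_\xi\rceil$. Here $m_\xi$ is the largest size of a $\xi$-component, or $1$ if there is none. To solve $\Theta'$ we run the algorithm of Theorem~\ref{thm:local}. An oracle query on at most one variable is trivial. To any other query, lying in a $\xi$-component, we apply Lemma~\ref{lem:branch} and solve the listed instances recursively.

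Each of these instances has smaller $\mu$, since $m_\xi$ is halved and no $m_{\xi'}$ grows. The recursion has depth $O(\log n)$, and each call makes $n^{O(\log n)}$ further calls.
\end{proof}

\section{Localization: the algebraic toolbox}\label{sec:tools}
\subsection{Absorption relative to a projection type}
Let $\xi\in\Xi_0$ and $B\le X$. We say that $B$ \emph{$\xi$-absorbs} $X$, written $B\abs_\xi X$, if there are $\ell$-ary terms $f_1,\dots,f_\ell$ that agree on all algebras avoiding $\xi$ and satisfy
\[f_i(B,\dots,B,X,B,\dots,B)\subseteq B\qquad\text{($X$ in position $i$)}.\]
For $\xi=0$, or if $X$ avoids $\xi$, this is ordinary \emph{absorption}. An algebra is \emph{tight} if it has no proper $\xi$-absorbing subalgebra for any $\xi\in\Xi_0$.

Write $f\star g$ for the term $f(g(\bar x_1),\dots,g(\bar x_\ell))$, with disjoint tuples of variables. The terms $f_i\star g_j$ show that $\abs_\xi$ is transitive, and that finitely many $\xi$-absorptions have common witnesses. The following consequences will be used without comment.
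\begin{itemize}
\item Define a relation from subalgebras by conjunction and existential quantification, and then replace some of them by $\xi$-absorbing ones. The new relation is empty or $\xi$-absorbs the old one. This covers intersections, homomorphic images, and preimages.
\item Quotients and finite products of tight algebras are tight. For a product, consider first a projection of an absorbing subalgebra and then its fibers.
\end{itemize}

We need one external result on absorption.

\begin{theorem}[Barto, Kozik, Willard~\cite{BKW}; see also {\cite[Proposition 4.4]{Kozik}}]\label{thm:diag}
Let $X$ be a finite idempotent algebra and $Q'\le Q\le X^\ell$. If $Q'$ is subdirect, $Q'$ absorbs $Q$, and $Q$ contains all constant tuples, then $Q'$ contains a constant tuple.
\end{theorem}

The next lemma adapts the Absorption Theorem~\cite{BK} and Zhuk's treatment of projective subalgebras~\cite{Zhuk21}. A subalgebra $B\le P$ is \emph{projective} if each term $f$ has a position with $f(P,\dots,P,B,P,\dots,P)\subseteq B$. The \emph{center} of $Q\le X\times P$ is $\{x:\{x\}\times P\subseteq Q\}$.

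\begin{lemma}\label{lem:center}
Let $P$ be tight and let $Q\le X\times P$ be subdirect.
\begin{enumerate}[(a)]
\item $P$ has no proper projective subalgebra.
\item The center of $Q$ is empty or absorbs $X$.
\item If $X$ is tight and $Q$ is linked, then $Q=X\times P$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Let $B$ be proper and projective. If some term has two suitable positions, then identifying variables gives a binary term witnessing absorption. Otherwise each term has a unique suitable position. These positions respect composition and the identities of $\bA$, so they define some $\xi\in\Xi$. The two terms of Lemma~\ref{lem:types} then witness $B\abs_\xi P$.

(b) By (a), for each proper $B\le P$ there is a term $f$ with $f(P,\dots,B,\dots,P)\supsetneq B$ for every position of $B$. Composing these terms by $\star$ gives one term $f$ that works for all $B$. Suppose that all arguments of $f$ except one, $x$, are in the center. Then the neighborhood of the result is $P$ or strictly contains the neighborhood of $x$. Hence the $|P|$-fold $\star$-power of $f$ witnesses absorption.

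(c) We first show that $Q$ has a nonempty center if any two elements of $P$ have a common neighbor. Otherwise, let $j\ge2$ be largest such that any $j$ elements have one, and choose $b_1,\dots,b_{j+1}$ without one. The relation
\[\{(x,y)\in P^2: x,y,b_3,\dots,b_{j+1}\text{ have a common neighbor}\}\]
is reflexive. Its center contains $b_3$ but not $b_1$, contrary to (b).

Now let $T\le P^2$ be the relation of having a common neighbor. It is reflexive, symmetric, and connected. If $T\neq P^2$, then some power $T'\ne P^2$ of $T$ satisfies $T'\circ T'=P^2$. By the first part $T'$ has a nonempty center, which equals $P$ by (b), a contradiction. So $Q$ has a nonempty center, which equals $X$ by (b).
\end{proof}

\begin{lemma}\label{lem:conn}
Let $\Gamma'\abs_\xi\Gamma\le X^2$, and let $T\le X$ be tight with $(c,c)\in\Gamma'$ for all $c\in T$. If $T$ is connected in $\Gamma$, then it is connected in $\Gamma'$.
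\end{lemma}
\begin{proof}
Polynomials with constants in $T$ preserve $\Gamma'$, so lying in the same component of $\Gamma'$ is a congruence of $T$. Let $c,d\in T$. The map $f_i(c,\dots,\cdot,\dots,c)$ sends a $\Gamma$-path from $c$ to $d$ to a $\Gamma'$-path from $c$ to $f_i(c,\dots,d,\dots,c)$. So the class of $c$ $\xi$-absorbs $T$, and therefore equals $T$.
\end{proof}

An algebra is \emph{abelian} if $f(\bar a,\bar u)=f(\bar a,\bar u')$ implies $f(\bar a',\bar u)=f(\bar a',\bar u')$ for all terms and tuples. We call it \emph{affine} if it is abelian and avoids every $\xi\in\Xi$. Affine algebras are closed under subalgebras and finite products. The next lemma is known~\cite{BKS}, and we recall the short proof.

\begin{lemma}\label{lem:affine}
Every affine algebra is tight and has a Mal'tsev term, that is, a term $m$ satisfying $m(x,x,y)=m(y,x,x)=y$.
\end{lemma}
\begin{proof}
Let $f(\bar x,y)$ be a term of least arity $\ell\geq2$ witnessing that a proper subalgebra $B$ absorbs an affine algebra. After iterating $f$ in $y$, we may assume $f(\bar x,f(\bar x,y))=f(\bar x,y)$. Take $\bar b$ in $B$ and put $y'=f(\bar b,y)\in B$. Then $f(\bar b,y)=f(\bar b,y')$, so $f(\bar x,y)=f(\bar x,y')$ for all $\bar x$. Thus identifying the last two variables gives a witness of smaller arity, which is impossible.

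The algebra $F$ of binary term operations of an affine algebra is again affine, and hence tight. The subalgebra of $F^2$ generated by $(x,y),(x,x),(y,x)$ is linked. By Lemma~\ref{lem:center} it contains $(y,y)$, which gives $m$.
\end{proof}

\subsection{States}
A \emph{state} for algebras $(D_i)$ is a family $\cU=(U_i,\kappa_i)$, where $\kappa_i$ is a congruence of $D_i$ and $U_i\le D_i$ lies in one $\kappa_i$-class. In the \emph{initial} state, $U_i=D_i$ and $\kappa_i$ is full. A state is \emph{tight} if all $U_i$ are. An \emph{absorbing step} keeps the $\kappa_i$ and replaces each $U_i$ by some $U_i'\abs_\xi U_i$, for a single $\xi$.

Let $R\le\prod D_i$ be subdirect. We put $R^\cU=R\cap\prod U_i$, and write $r\equiv r'$ if $(r_i,r'_i)\in\kappa_i$ for all $i$. For $\Psi\le R^2$, let $\Psi^\cU=\Psi\cap(R^\cU)^2$, and let $\Psi_i\le D_i^2$ be the projection of $\Psi$ to coordinate $i$. We call $R$ \emph{faithful} for $\cU$ if the following hold.
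\begin{enumerate}
\item[(F1)] $R^\cU$ is subdirect in $\prod U_i$.
\item[(F2)] Let $\Psi\le R^2$ be reflexive and contained in $\equiv$, let $\sigma\subseteq\kappa_i$ be a congruence of $D_i$, and let $T\le U_i/\sigma$ be tight. If $T$ is connected in $\Psi_i/\sigma$, then it is connected in $(\Psi^\cU)_i/\sigma$.
\end{enumerate}
Every subdirect relation is faithful for the initial state.

\begin{lemma}\label{lem:faith}
Let $R$ be faithful for $\cU$.
\begin{enumerate}[(a)]
\item If (F1) holds after an absorbing step, then $R$ remains faithful.
\item Let $\widetilde R$ be the image of $R$ under $r\mapsto(r_{i(j)}/\rho_j)_j$, where each $\rho_j\subseteq\kappa_{i(j)}$ is a congruence. Assume that every $i$ for which $\kappa_i$ is not full occurs among the $i(j)$. Then $\widetilde R$ is faithful for the state $(U_{i(j)}/\rho_j,\kappa_{i(j)}/\rho_j)$.
\end{enumerate}
\end{lemma}
\begin{proof}
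For (a), let $\cU'$ be the new state and apply Lemma~\ref{lem:conn} to $(\Psi^{\cU'})_i/\sigma\abs_\xi(\Psi^\cU)_i/\sigma$. For (b), the preimage in $R^2$ of a relation as in (F2) is reflexive and contained in $\equiv$. Apply (F2) to this preimage.
\end{proof}

\subsection{Tops, circuits, and centralizers}
Fix a tight state. A \emph{top over $i$} is a pair $\tau=(i,\sigma)$, where $\sigma$ is maximal among the congruences of $D_i$ that are contained in $\kappa_i$ and do not contain $U_i^2$. There is at least one top over $i$ if $|U_i|\ge2$. The algebra $L_\tau=U_i/\sigma$ is tight and has at least two elements. The \emph{value} of a tuple $r$ at $\tau$ is $r_i/\sigma$. For a set $J$ of tops we put $L_J=\prod_{\tau\in J}L_\tau$.

Let $R$ be faithful, and let $P(R)$ be the image of $R^\cU$ in the product of all $L_\tau$. A set $J$ of tops is \emph{independent} if $P(R)$ projects onto $L_J$. A \emph{circuit} is a minimal dependent set. By (F1), circuits have at least two elements.

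\begin{lemma}\label{lem:dep}
Let $J$ be independent and $J\cup\{\tau\}$ dependent. If $r,r'\in R$ satisfy $r\equiv r'$ and agree on $J$, then they agree on $\tau$. Moreover, a vector belongs to $P(R)$ if and only if, for each circuit, it agrees on that circuit with some element of $P(R)$.
\end{lemma}
\begin{proof}
Let $\tau=(i,\sigma)$, and let $\Psi$ consist of the pairs $r\equiv r'$ that agree on $J$. If $\Psi_i\not\subseteq\sigma$, then the maximality of $\sigma$ implies that $L_\tau$ is connected in $\Psi_i/\sigma$. By (F2), the projection of $P(R)$ to $L_J\times L_\tau$ is linked. By Lemma~\ref{lem:center} it is full, a contradiction.

For the second assertion, let $v$ satisfy the condition. Take $r\in R^\cU$ agreeing with $v$ on a maximal independent set $J$. Any other top $\tau$ lies in a circuit contained in $J\cup\{\tau\}$. The first assertion shows that $r$ agrees with $v$ on $\tau$.
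\end{proof}

The \emph{centralizer} $\theta_\tau$ of $\tau=(i,\sigma)$ consists of the pairs $(a,a')\in D_i^2$ such that, for all binary polynomials $f$ of $D_i/\sigma$ and all $u,u'\in L_\tau$,
\[f(a/\sigma,u)=f(a/\sigma,u')\iff f(a'/\sigma,u)=f(a'/\sigma,u').\]
It is an equivalence preserved by unary polynomials, and hence a congruence. We call $\tau$ \emph{central} if $\theta_\tau$ is full.

\begin{lemma}\label{lem:align}
Let $\tau=(i,\sigma)$ and $\tau'=(j,\sigma')$ be distinct tops in a circuit $I$. For all $r,r'\in R$ we have $(r_i,r'_i)\in\theta_\tau$ if and only if $(r_j,r'_j)\in\theta_{\tau'}$.
\end{lemma}
\begin{proof}
Assume $(r_i,r_i')\in\theta_\tau$. Take $u,u'\in L_{\tau'}$ and a binary polynomial $f$ of $D_j/\sigma'$. As $R$ is subdirect, $f$ lifts to a polynomial of $R$. Since $I\setminus\{\tau\}$ is independent, there are $p,p'\in R^\cU$ that have values $u,u'$ at $\tau'$ and agree on $I\setminus\{\tau,\tau'\}$.

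Now $f(r,p)\equiv f(r,p')$, and these two tuples also agree on $I\setminus\{\tau,\tau'\}$. By Lemma~\ref{lem:dep}, they agree on $\tau'$ exactly when they agree on $\tau$. The same holds with $r'$ in place of $r$. The two conditions at $\tau$ are equivalent by assumption, and hence so are those at $\tau'$. The converse is symmetric.
\end{proof}

\begin{lemma}\label{lem:central}
If $\tau=(i,\sigma)$ is central and the unary relation $D_i$ is faithful for $(U_i,\kappa_i)$, then $L_\tau$ is affine.
\end{lemma}
\begin{proof}
Put $L=L_\tau$ and take distinct $u,u'\in L$. Let $\Gamma$ be the set of pairs $(g(u),g(u'))$, where $g$ is a unary polynomial of $D_i/\sigma$. This is a reflexive subalgebra contained in $\kappa_i/\sigma$. By the maximality of $\sigma$, the set $L$ is connected in $\Gamma$. By (F2) it is connected in $\Gamma\cap L^2$, so Lemma~\ref{lem:center} gives $L^2\subseteq\Gamma$.

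Thus any two tuples $\bar u,\bar u'$ over $L$ are the images of $u,u'$ under a common tuple of unary polynomials. Centrality allows us to change the other arguments of a term one at a time, so $L$ is abelian.

Suppose that a subalgebra of $L$ maps onto $\xi\in\Xi$, and choose $u,u'$ in it with different images. Consider the pairs in $L^2$ of the form $(f(u,\bar d),f(u',\bar d))$, where $f$ is a term with $\xi(f)=1$ and $\bar d$ is a tuple over $D_i/\sigma$. They form a subalgebra containing $(u,u')$. Since $L^2\subseteq\Gamma$, this subalgebra is projective, with position $\xi(h)$ suitable for a term $h$. By Lemma~\ref{lem:center}(a) it equals $L^2$.

So $f(u,\bar d)=f(u',\bar d)$ for some such $f$ and $\bar d$. By centrality, $f(u,u,\dots,u)=f(u',u,\dots,u)$. The two sides have different images in $\xi$, a contradiction.
\end{proof}

\subsection{Cuts}
Let the state be tight, let $Y$ be a set of coordinates, and let $r^*\in R^\cU$. The \emph{cut over $Y$ at $r^*$} changes the state at each $i\in Y$ as follows. The congruence $\kappa_i$ is intersected with the congruences of all tops over $i$. The set $U_i$ is intersected with the class of $r_i^*$ in this new congruence. Every such $U_i$ with at least two elements shrinks.

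We call $Y$ \emph{separated} if $P(R)$ is the product of its projections to the tops over $Y$ and to the remaining tops. By Lemma~\ref{lem:dep}, this holds if no circuit contains tops of both kinds.

\begin{lemma}\label{lem:cut}
A faithful relation remains faithful after a cut over a separated set.
\end{lemma}
\begin{proof}
Let $\cU'$ be the new state and fix a coordinate $i$. Let $J_0$ be a maximal independent set of tops over $i$. If $i\in Y$, extend it to a maximal independent set $J_0\sqcup J$ of tops over $Y$. If $i\notin Y$, let $J$ be any maximal independent set of tops over $Y$. In both cases $J_0\sqcup J$ is independent. By Lemma~\ref{lem:dep}, a tuple $r\in R^\cU$ lies in $R^{\cU'}$ exactly when $r_i\in U_i'$ and $r$ agrees with $r^*$ on $J$.

We claim that $R^\cU$ projects onto $U_i\times L_J$. Otherwise this projection is not linked, by Lemma~\ref{lem:center}. Let $\Psi$ consist of the pairs $r\equiv r'$ agreeing on $J$. By (F2), $U_i$ is not connected in $\Psi_i$, so $\Psi_i\subseteq\sigma$ for some top $(i,\sigma)$. On $R^\cU$, the value at this top is then a function of the values on $J$, and also a function of the values on $J_0$. By independence it is constant, which is impossible. This proves the claim, and (F1) follows.

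Now take $\Psi,\sigma,T$ as in (F2) for $\cU'$, with $T$ connected in $\Psi_i/\sigma$. Then $T$ is connected in $\Gamma=(\Psi^\cU)_i/\sigma$. The two tuples of a pair in $\Psi^\cU$ agree on $J$. Recording their common values defines a relation $Q\le\Gamma\times L_J$. By the claim, the center $C$ of $Q$ contains all loops on $U_i/\sigma$. By Lemmas~\ref{lem:center} and~\ref{lem:conn}, $T$ is connected in $C$.

A path in $C$ starting in $T$ stays in the $\kappa_i'$-class of $U_i'$. Each of its edges is realized by a pair in $\Psi^\cU$ agreeing with $r^*$ on $J$. Such a pair belongs to $\Psi^{\cU'}$, as required.
\end{proof}

The last tool describes how identifying two coordinates can create a dependency.

\begin{lemma}\label{lem:split}
Let $R$ be faithful for a tight state, and let $I$ be an independent set of tops. Let $y,y'$ be coordinates with the same algebra and the same state. Assume that for each $a\in U_y$ some $r\in R^\cU$ has $r_y=r_{y'}=a$. Then at least one of the following holds.
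\begin{enumerate}[(a)]
\item There is $\tau=(i,\sigma)\in I$ such that, for $r\in R$, the class $r_i/\theta_\tau$ is determined by $(r_y,r_{y'})$.
\item Every vector in $L_I$ is attained by some $r\in R$ such that $r_y=r_{y'}$ and each $r_i$ lies in the $\kappa_i$-class of $U_i$.
\end{enumerate}
\end{lemma}
\begin{proof}
Pass to the image $\widetilde R$ of $R$ in
\[D_y\times D_{y'}\times\prod_{(i,\sigma)\in I}D_i/\sigma\times\prod_iD_i/\kappa_i .\]
It is faithful by Lemma~\ref{lem:faith}(b). The coordinate belonging to $\tau\in I$ has just one top. This top corresponds to $\tau$, and its centralizer corresponds to $\theta_\tau$. The coordinates in the last product have no tops.

We shrink the states at $y$ and $y'$ in the same way, keeping $\widetilde R$ faithful and $I$ independent. The tuples with $r_y=r_{y'}=a$, for $a$ in the current $U_y$, remain available throughout.

If $U_y$ is not tight, replace both $U_y$ and $U_{y'}$ by the same proper $\xi$-absorbing subalgebra. The new restricted relation is nonempty and $\xi$-absorbs the old one, so it still projects onto the tight algebra $L_I$. Hence (F1) holds, and Lemma~\ref{lem:faith}(a) applies.

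Suppose that $U_y$ is tight and $|U_y|\ge2$. If a circuit contains both a member of $I$ and a top over $y$ or $y'$, then Lemma~\ref{lem:align} gives (a). Otherwise $\{y,y'\}$ is separated, and we cut over it at a tuple with $r_y=r_{y'}$. The relation stays faithful by Lemma~\ref{lem:cut}, and $I$ stays independent.

If (a) is never obtained, we finish with $U_y=U_{y'}=\{a\}$ and $I$ independent. This gives (b).
\end{proof}

\section{Shrinking the domains of a consistent instance}\label{sec:descent}
From now on we write an instance $\Theta$ in incidence form. Its \emph{nodes} are its variables and its constraints, and the domain of a constraint node is its relation. For each variable $y$ in the scope of a constraint $w$ there is a \emph{link} $w\to y$. It requires the value of $y$ to be the corresponding entry of the value of $w$. A set of nodes is \emph{closed} if, together with each variable, it contains all constraints on that variable.

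A \emph{cover} $W$ of $\Theta$ consists of copies of nodes and copies of links, each link joining copies of its original ends. A solution or a state of $\Theta$ induces one of $W$. A cover is \emph{subdirect} if its solution set $\Sol(W)$ is subdirect. Deleting links or splitting nodes preserves this property. Covers are used only in proofs.

\subsection{Two consistency conditions}
Let $\xi\in\Xi_0$. In incidence form, the $\xi$-components are the components induced by the nodes whose domains $D_y$ involve $\xi$. A \emph{$\xi$-piece} is a cover of one of two kinds:
\begin{itemize}
\item a single link between two nodes avoiding $\xi$, or
\item a $\xi$-component with all links leaving it, each ending at a private copy of its other end.
\end{itemize}
A \emph{reduction} is a family $V=(V_y)$ with $V_y\le D_y$. It is \emph{$\xi$-consistent} if every $\xi$-piece has a subdirect solution set within $V$. The largest $\xi$-consistent reduction inside $V$ is found by \emph{pruning}: repeatedly replace a set $V_y$ by the values that a copy of $y$ takes in the solutions of a piece. If a set becomes empty, then there is no such reduction.

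Our first condition strengthens singleton arc consistency.
\begin{enumerate}
\item[(C1)] For all $\xi\in\Xi_0$, all nodes $x,y$, and all $a\in D_y$, there is a $\xi$-consistent reduction $V$ with $|V_x|=1$ and $a\in V_y$.
\end{enumerate}
It implies that all pieces are subdirect, and that each link $w\to y$ is a surjective homomorphism $D_w\to D_y$.

The \emph{alignment graph} has a vertex $(y,\theta)$ for each node $y$ and each congruence $\theta$ of $D_y$ that is not full. For each link $w\to y$, it joins $(y,\theta)$ to $(w,\theta')$, where $\theta'$ is the preimage of $\theta$. The nodes occurring in one component of this graph form a \emph{strand}. Every strand is closed.
\begin{enumerate}
\item[(C2)] The instance induced by any strand has a subdirect solution set.
\end{enumerate}

\subsection{Absorbing steps}
A \emph{$\xi$-forest} is a cover formed from disjoint copies of $\xi$-pieces and of single nodes avoiding $\xi$. Copies of the same node avoiding $\xi$ may be identified, provided that no cycle of pieces arises. Within a $\xi$-consistent reduction, every $\xi$-forest has a subdirect solution set. By (C1), identifying all copies of one node in a $\xi$-forest therefore gives a subdirect cover.

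\begin{lemma}\label{lem:lift}
Assume (C1). Let $U$ be a reduction within which every subdirect cover has a subdirect solution set. Let $V_y\abs_\xi U_y$ for all $y$, and assume that every $\xi$-forest has a solution within $V$. Then there is a reduction $U'$ inside $V$ such that
\begin{enumerate}[(a)]
\item each $U_y'$ $\xi$-absorbs $U_y$ and has no proper $\xi$-absorbing subalgebra, and
\item every subdirect cover has a subdirect solution set within $U'$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take a minimal $U'$ inside $V$ such that $U'_y\abs_\xi U_y$ for all $y$ and every $\xi$-forest has a solution within $U'$. A pruning step preserves the first property, as pieces are subdirect within $U$. It also preserves the second. Indeed, we can attach the relevant piece at every copy of a node avoiding $\xi$, while a copy of any other node already lies in a copy of its piece. By minimality, $U'$ is $\xi$-consistent.

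Let $x$ avoid $\xi$, and let $F$ be a $\xi$-forest containing $\ell\ge1$ copies of $x$. Project its solutions within $U'$ and within $U$ to these copies, obtaining $Q'$ and $Q$. The relation $Q'$ is subdirect in $(U_x')^\ell$ and absorbs $Q\cap(U_x')^\ell$. Identifying the copies of $x$ gives a subdirect cover, so $Q$ contains all constant tuples over $U_x$. By Theorem~\ref{thm:diag}, the set
\[E(F)=\{a:(a,\dots,a)\in Q'\}\]
is nonempty, and it absorbs $U_x'$.

Forests are closed under disjoint union, so there is a smallest set $E(F)$. By the minimality of $U'$ it equals $U'_x$. Hence, for any $a\in U_x'$, every forest has a solution within $U'$ giving $a$ to all copies of $x$. By minimality again, $U_x'$ has no proper absorbing subalgebra.

Now let $y$ lie in a $\xi$-component, and let $B\abs_\xi U_y'$. The solutions of its piece within $U'$ that give $y$ a value in $B$ $\xi$-absorb all its solutions within $U'$. By the preceding paragraph, they still take all values at the pendant nodes. Shrinking the sets on the component to their projections gives a $\xi$-consistent reduction. So $B=U_y'$, which proves (a).

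For (b), let $W$ be a subdirect cover. Split each node avoiding $\xi$ into one copy per incident link. Every component of the result is an isolated node or maps to a piece, so the result is subdirect within $U'$.

Now undo the splittings, identifying two copies of a node $x$ at a time. All intermediate covers are subdirect, and hence subdirect within $U$. Theorem~\ref{thm:diag}, applied to the two copies as above, gives a solution within $U'$ after the identification. At any copy of a node $y$, the values of these solutions $\xi$-absorb $U_y$ and lie in $U_y'$. By (a) they fill $U_y'$.
\end{proof}

\subsection{Descent to a solution}
\begin{theorem}\label{thm:descent}
Suppose that $\Theta$ satisfies (C1) and (C2) and has a solution. Let $B\abs_\xi D_x$. There is a sequence of states of $\Theta$, beginning with the initial one, such that
\begin{enumerate}[(i)]
\item each state arises from the previous one by an absorbing step or by a cut over all nodes;
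\item for every subdirect cover $W$, the relation $\Sol(W)$ is faithful for all these states;
\item in the last state all $U_y$ are singletons, and they form a solution $s^*$ with $s^*(x)\in B$.
\end{enumerate}
\end{theorem}
\begin{proof}
Fix a solution $s$. Besides (ii), we maintain a binary term $b$ such that
\begin{equation}\label{eq:b}
b(s(y),U_y)\subseteq U_y\text{ for all }y,\qquad\text{and $b$ is the first projection on every affine algebra.}
\end{equation}
Initially, $b$ is the first projection.

\paragraph{Absorbing steps.}
First apply Lemma~\ref{lem:lift} with $V_x=B$ and all other sets unchanged. Its hypothesis on forests holds by (C1). Later, whenever some $U_y$ has a proper $\xi'$-absorbing subalgebra, apply the lemma for $\xi'$ with $V=U$. This strictly shrinks the state. In both cases (ii) is preserved by Lemma~\ref{lem:faith}(a).

To preserve~\eqref{eq:b}, let $\mathcal P(U)$ be the algebra of binary terms satisfying its first part. The intersection $\mathcal P(U)\cap\mathcal P(U')$ contains the second projection and $\xi$-absorbs $\mathcal P(U)$, where $\xi$ is the type of the step. Identify terms that agree on all affine algebras. The image of $\mathcal P(U)$ is affine, and hence tight. So the intersection has the same image, and it contains a suitable new $b$.

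\paragraph{Choosing values for the tops.}
Suppose that the state is tight and that some $U_y$ is not a singleton. We define a value $v_\tau$ for each top $\tau=(y,\sigma)$ of $\Theta$.

If $\tau$ is central, then $L_\tau$ is affine by Lemma~\ref{lem:central}, as a single node is a subdirect cover. Thus $b(c,\cdot)$ is constant on $L_\tau$ for $c\in L_\tau$. By centrality, so is $b(s(y)/\sigma,\cdot)$. Let $v_\tau\in L_\tau$ be its value.

For each component $K$ of the alignment graph, choose a solution $m_K$ of its strand within $U$. It exists by (C2) and (ii). If $\tau$ is not central, let $v_\tau=m_K(y)/\sigma$, where $K$ contains $(y,\theta_\tau)$.

We claim that, for every subdirect cover $W$, the vector induced by $v$ belongs to $P(\Sol(W))$. By Lemma~\ref{lem:dep}, it is enough to attain it on each circuit $I$ of $W$. By Lemma~\ref{lem:align}, the tops of $I$ are all central or all noncentral. In the first case, take any solution $m$ of $W$ within $U$. Then $b(s,m)$ is a solution within $U$ agreeing with $v$ on $I$.

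\paragraph{Noncentral circuits.}
Delete links from $W$ for as long as $I$ remains a circuit. This does not change the projection to $I$, which by Lemma~\ref{lem:dep} is always the graph of a function on $L_{I\setminus\{\tau\}}$. So we may assume that deleting any link makes $I$ independent.

Fix $\tau=(z,\sigma)\in I$, and define $\pi(r)=r(z)/\theta_\tau$ for $r\in\Sol(W)$. This map is nonconstant. By Lemma~\ref{lem:align}, its kernel does not depend on the choice of $\tau\in I$.

Let $y$ be an end of a link of $W$. Move this end of the link to a new copy $y'$ of $y$, obtaining a subdirect cover $W^-$. The link is subdirect within $U$, so $I$ is independent in $W^-$. Apply Lemma~\ref{lem:split} to $\Sol(W^-)$. Its outcome (b) would give two solutions $r\equiv r'$ of $W$ that agree on $I\setminus\{\tau\}$ but not on $\tau$, contrary to Lemma~\ref{lem:dep}. So outcome (a) holds, and there is a homomorphism $\varphi_y$ on $D_y$ with
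\[\pi(r)=\varphi_y(r(y))\qquad\text{for all }r\in\Sol(W).\]
Such a $\varphi_y$ also exists if $y$ carries a top $\tau'\in I$, and then its kernel is $\theta_{\tau'}$.

Since $\pi$ is nonconstant, all these nodes lie in one connected component of $W$, and all other nodes are isolated. For a link $w\to y$, the map $\varphi_w$ is the composition of the link with $\varphi_y$, because every value of $w$ occurs in a solution. Hence the pairs $(y,\ker\varphi_y)$ correspond to vertices of a single component $K$ of the alignment graph. Now $m_K$, extended arbitrarily to the isolated nodes, induces a solution of $W$ within $U$ that agrees with $v$ on $I$. This proves the claim.

\paragraph{The cut.}
Iterate $b$ in its second variable so that $b(p,b(p,q))=b(p,q)$ holds in $\bA$. This preserves~\eqref{eq:b}. The map $b(s,\cdot)$ respects congruences and preserves the solutions within $U$ of every cover. So we may replace $v$ by $b(s,v)$, which also satisfies the claim and is fixed by $b(s,\cdot)$.

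We cut over all nodes, choosing the classes given by $v$. For each subdirect cover this is a cut at one of its solutions, so Lemma~\ref{lem:cut} preserves (ii). Condition~\eqref{eq:b} is preserved because $v$ is fixed.

The process ends with singletons. They form a solution, since each link is a subdirect cover.
\end{proof}

We also need to know that agreeing with $s^*$ on a few nodes costs only a bounded number of degrees of freedom. Let $N=\max|D_y|$ and $c=3N^2$.

\begin{lemma}\label{lem:dense}
In Theorem~\ref{thm:descent}, assume that all $D_y$ are tight. Let $W$ be a subdirect cover, $Y$ a set of at most three of its nodes, and $J$ an independent set of its tops in the initial state. There is $J'\subseteq J$ with $|J\setminus J'|\le c$ such that the solutions of $W$ agreeing with $s^*$ on $Y$ project onto $L_{J'}$.
\end{lemma}
\begin{proof}
Let $R$ be the image of $\Sol(W)$ in $\prod_{y\in Y}D_y\times L_J$. Each factor of $L_J$ is simple, so its coordinate has exactly one top. We follow the descent on the coordinates $Y$ only, keeping $R$ faithful and the current $J$ independent. Condition (F1) at $Y$ always follows from Theorem~\ref{thm:descent}(ii). In an absorbing step, the projection onto the tight algebra $L_J$ remains full, so Lemma~\ref{lem:faith}(a) applies.

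Before a cut, choose a maximal independent set $J_0$ of tops over $Y$. Then choose a maximal $J_1\subseteq J$ such that $J_0\cup J_1$ is independent. By Lemma~\ref{lem:dep}, the values on $J_0\cup J_1$ determine those on $J$. Therefore $2^{|J\setminus J_1|}\le|L_{J_0}|\le N^3$.

Project away $J\setminus J_1$, using Lemma~\ref{lem:faith}(b). Now $Y$ is separated. By Lemma~\ref{lem:cut}, the cut at $s^*$ keeps $R$ faithful, and $J_1$ remains independent. There are at most $N$ cuts, so we discard at most $3N\log_2N\le c$ tops.
\end{proof}

\section{The localization algorithm}\label{sec:algorithm}
We first explain how to store the relations $P(R)$, in the spirit of~\cite{BD}. For each isomorphism class of simple tight algebras, choose a Mal'tsev operation $m$. For affine algebras we take a Mal'tsev term. For the others we take the discriminator, given by $m(x,y,z)=z$ if $x=y$ and $m(x,y,z)=x$ otherwise.

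\begin{lemma}\label{lem:maltsev}
Let $R$ be a subdirect relation on tight algebras, with the initial state. Then $P(R)$ is closed under the coordinatewise operation $m$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:dep}, it suffices to consider the projection to a circuit. Fixing the values of all but two of its tops gives an isomorphism between the two remaining factors. This settles circuits of size two. In a larger circuit any two tops are independent, so all its tops are central by Lemma~\ref{lem:align}. By Lemma~\ref{lem:central} the factors are affine, and $m$ is the same term on all of them.
\end{proof}

A \emph{frame} of $P(R)$ consists of a maximal independent set $J$, a vector $p\in P(R)$, and, for each $\tau\in J$ and $u\in L_\tau$, the vector $p^{\tau,u}\in P(R)$ that has value $u$ at $\tau$ and agrees with $p$ on $J\setminus\{\tau\}$. Starting from $q=p$ and applying $q\mapsto m(q,p,p^{\tau,u})$ once for each $\tau$, we can compute the vector of $P(R)$ with any prescribed values on $J$.

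\begin{proof}[Proof of Theorem~\ref{thm:local}]
We work in incidence form and use recursion on the largest domain size $N$. All domains are subalgebras of $\bA^j$ for $j\le k$, so the algebraic information about them is a fixed finite table. If $N=1$, we check the links directly.

Otherwise we perform the following steps in order. Whenever a domain shrinks we start again, and if a domain becomes empty we reject. Every recursive call and every oracle query will be induced by a closed set of nodes, with smaller or equal domains. Such an instance corresponds to a restriction of the input.

\paragraph{Step 1: enforcing (C1).}
We treat $\xi=0$ first. This needs no oracle and makes all links surjective, so all $\xi$-components are closed. For $\xi\in\Xi$, pruning can then be done with the oracle, because pendant links only restrict domains. The variables of any such query lie in one $\xi$-component of the input.

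For each node $x$ and each $a\in D_x$, prune the reduction that fixes $x$ to $a$. Let $E_y$ be the set of values of $y$ that survive for at least one $a$. It contains the value of $y$ in every solution. It is closed under terms, since applying a term to $\xi$-consistent reductions gives a family of sets that survives pruning. If $E_y\ne D_y$, we replace $D_y$ by $E_y$.

\paragraph{Step 2: enforcing (C2).}
Fixing the value of one node of a strand confines each of its nodes to a class of a congruence that is not full. We find these classes by following the alignment graph. So recursive calls with smaller $N$ determine all projections of the solution set of the strand. We shrink the domains to these projections.

\paragraph{Step 3: absorption.}
If some $D_x$ has a proper $\xi$-absorbing subalgebra, we replace $D_x$ by it. This preserves satisfiability by Theorem~\ref{thm:descent}.

\paragraph{Step 4: all domains are tight.}
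Order the links so that those at the same variable are consecutive. Let $\Theta_i$ consist of all nodes and the first $i$ links. We maintain that $\Theta_i$ is subdirect and that we know a frame, with data $J$ and $p$, of $P_i=P(\Sol(\Theta_i))$ for the initial state. For $i=0$ this is immediate.

Let $w\to y$ be the next link. List the polynomially many vectors of $P_i$ that differ from $p$ in at most $c+1$ positions of $J$. For each listed vector $q$, each node $z$, and each $a\in D_z$, decide whether $\Theta_{i+1}$ has a solution with top values $q$ and with value $a$ at $z$.

These tests are recursive calls with smaller $N$, since prescribing $q$ shrinks every domain of size at least two. To keep the calls closed, we also try all values of $y$, impose the links already added at $y$ as domain restrictions, and discard $y$ and the later, isolated variables.

Let $K_z$ be the set of values found at $z$. Suppose that $\Theta$ is satisfiable, and let $s^*$ be given by Theorem~\ref{thm:descent}. Apply Lemma~\ref{lem:dense} to $\Theta_i$ with $Y=\{w,y,z\}$. It gives a solution of $\Theta_i$ that agrees with $s^*$ on $Y$ and with $p$ on all but $c$ positions of $J$. This solution satisfies the new link, so $s^*(z)\in K_z$.

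Therefore we may reject if some $K_z$ is empty. If some $K_z$ generates a proper subalgebra of $D_z$, we may shrink $D_z$ to it and start again. In the remaining case, $\Theta_{i+1}$ is subdirect.

It remains to update the frame. Let $J'\subseteq J$ with $|J\setminus J'|\le c$. By Lemma~\ref{lem:maltsev}, $J'$ is independent in $P_{i+1}$ exactly when $P_{i+1}$ contains a vector agreeing with $p$ on $J'$, as well as vectors realizing all changes of $p$ in a single position of $J'$. Any such vectors are on our list, so we can test this condition.

If $\Theta$ is satisfiable, then Lemma~\ref{lem:dense} shows that some $J'$ passes the test. So we reject if none does. Otherwise we choose a maximal one. By Lemma~\ref{lem:dep}, its values determine those on $J$, and hence those on all tops. Together with the vectors just found, it forms a frame of $P_{i+1}$.

If all links have been added, then $\Theta$ is subdirect and we accept.

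\paragraph{Running time.}
The number of restarts is at most the sum of the domain sizes. Each pass takes polynomial time and makes polynomially many recursive calls and oracle queries. The recursion depth is at most $|\bA|^k$, which is a constant.
\end{proof}

\section{Targets with a hard biclique}\label{sec:hard}
The following reduction is an algebraic version of the biclique construction in~\cite{OR}.

\begin{proof}[Proof of Theorem~\ref{thm:main}(2)]
Assume that $\bH$ is a core with a hard biclique $(A,B)$, witnessed by two positions of a relation $R$. We first allow constraints that fix a variable to a constant.

Let $\Lambda$ be a relation preserved by all idempotent polymorphisms. Write its $\ell$ tuples as the rows of a matrix, and assume that the columns are distinct. View $\bH^\ell$ as an instance, fix each diagonal element to its constant, and take the columns as \emph{terminals}. The solutions are the idempotent $\ell$-ary polymorphisms. So their projection to the terminals is exactly $\Lambda$. We call this instance the \emph{gadget} for $\Lambda$.

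The relation $(A_0\times B_0)\cup(A_1\times B_1)$ is preserved by all idempotent polymorphisms. After exchanging $B_0$ and $B_1$ if necessary, its two columns are distinct. Call its gadget a \emph{connector}. Similarly, each 3-clause has a gadget for the triples in $B^3$ whose parts satisfy the clause. Let $q$ bound the sizes of these gadgets.

Given a \textsc{3-Sat} formula, create a set $X$ with one element for each variable occurring in it. Add a gadget for each clause, and let $Y$ be the set of their terminals. Join each terminal to the corresponding element of $X$ by a connector. This instance is satisfiable exactly when the formula is.

For every $x\in X$ and $y\in Y$, add a constraint $R$ with $x,y$ in the two chosen positions and new variables elsewhere. Since $x$ takes a value in $A$ and $y$ takes a value in $B$, satisfiability is unchanged. In the Gaifman graph, $X$ is now complete to $Y$.

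The new variables are simplicial, so they can only be the ends of an induced path. Consider an induced path without them. If it misses $X$, it lies in one clause gadget and its three connectors. If it misses $Y$, it has at most $2q+1$ vertices. If it meets both sets, it has at most three vertices in $X\cup Y$, and each of the at most four remaining segments lies in one gadget. Hence the instance is $P_{4q+6}$-free.

To remove the constants, add a copy of $\bH$ and identify each fixed variable with its constant. Every solution acts on this copy as an automorphism, because $\bH$ is a core. So the new instance is equivalent. Its Gaifman graph is obtained from an induced subgraph of the old one by adding $|\bH|$ vertices, and hence it is $P_t$-free for $t=(|\bH|+1)(4q+6)$.

The number of variables is quadratic in the size of the formula, and linear if $R$ is binary. The ETH lower bounds follow from the Sparsification Lemma~\cite{IPZ}.
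\end{proof}

If $H$ is loopless, then these instances have no loops, which completes the proof of Corollary~\ref{cor:ext}.

\begin{example}
Let $W_k$, for odd $k\ge5$, be the wheel with hub $0$ and rim $1,\dots,k$. It is a core, and we show that $A=\{0,1\}$ and $B=\{2,k\}$ form a hard biclique.

An idempotent polymorphism $f$ preserves common neighborhoods, and in particular $A$, $B$, and the rim. Odd cycles are projective~\cite{LT}, so on the rim $f$ is the projection to some position $i$. Let $a$ be a tuple over $A$. If $a_i=0$, then $a$ is adjacent to the tuple with $3$ in position $i$ and $2$ elsewhere, so $f(a)=0$. The same conclusion holds over $\{0,2\}$ by symmetry. If $a_i=1$, then $a$ is adjacent to a tuple over $\{0,2\}$ with $0$ in position $i$, so $f(a)=1$.

Thus $W_k$-\textsc{Coloring} is \NP-complete in $P_t$-free graphs for some $t$. In particular, the remark in the May 2022 version of~\cite{DLOPR}, that these problems are quasipolynomial for all $t$, is incompatible with the ETH.
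\end{example}

\section{Conclusion}
We close with two problems that our results leave open.

\paragraph{Polynomial time.}
Our algorithm is quasipolynomial, whereas \textsc{List 3-Coloring} of $P_t$-free graphs is now known to be polynomial~\cite{Poly3}. Theorem~\ref{thm:local} itself has polynomial overhead, but we apply it at logarithmically many nested levels.

\begin{question}
If the core of $\bH$ has no hard biclique, is $\CSP(\bH)$ polynomial on $P_t$-free instances for every $t$?
\end{question}

\paragraph{Subdivided claws.}
Theorem~\ref{thm:local} makes no assumption on the Gaifman graph, so it applies in any hereditary class. For graphs with no long induced claw, the algorithm of~\cite{DLOPR} suggests that matching techniques will also be needed.

\begin{question}
For which graphs $H$ is \Ext{} quasipolynomial in $F$-free graphs for every subdivided claw $F$?
\end{question}

\end{document}
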